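\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Hi}{H^\infty}
\newcommand{\Li}{L^\infty}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Common divisors over $H^\infty$]{Common divisors, closed submodules and closed ideals over $H^\infty$}
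\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any finite set of functions in $L^\infty$ of the circle has an approximate common divisor in the $H^\infty$-module that it generates. This statement contains both the corona theorem and the Chang--Marshall solution of the Douglas problem. It implies that the countably generated norm closed $H^\infty$-submodules of $L^\infty$ are exactly the closures of increasing unions of cyclic modules. In particular, we list all countably generated closed ideals of $H^\infty$, with no hypothesis on the hull, and we show that each of them has two generators.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The subject of this paper is the structure of the norm closed subspaces of $\Li=\Li(\bT)$ that are invariant under multiplication by $\Hi$. We call them \emph{closed submodules}. Examples are the closed ideals of $\Hi$, the closed algebras between $\Hi$ and $\Li$, and the closed ideals of those algebras. A set \emph{generates} a closed submodule $\M$ if $\M$ is the smallest closed submodule containing it. Thus the countably generated closed ideals of $\Hi$ include the closures of all finitely generated ideals.

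Let us recall what is known. For the weak-$*$ topology there is a complete answer (see \cite{Helson}).

\begin{theorem}[Beurling, Helson, Lowdenslager, Wiener]\label{T:beurling}
Every weak-$*$ closed submodule of $\Li$ has the form $q\Hi$ with $|q|=1$ almost everywhere, or the form $1_E\Li$ with $E\subset\bT$ measurable.
\end{theorem}

The norm closed ideals of the disc algebra were determined by Beurling and Rudin \cite{Rudin}. Over $\Hi$, the two basic results for the norm topology are the following \cite{Carleson,Chang,Marshall}.

\begin{theorem}[Carleson]\label{T:corona}
If $g_1,\dots,g_n\in\Hi$ and $\sum|g_j|$ is bounded below on the open unit disc $\bD$, then $g_1\Hi+\dots+g_n\Hi=\Hi$.
\end{theorem}

\begin{theorem}[Chang, Marshall]\label{T:CM}
Every closed algebra between $\Hi$ and $\Li$ is generated, as a closed algebra, by $\Hi$ and complex conjugates of inner functions.
\end{theorem}

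Constructive proofs of Theorem \ref{T:CM} were given by Sundberg \cite{Sundberg} and Vol'berg \cite{Volberg}.

Finding a Beurling--Rudin description of the closed ideals of $\Hi$ is an old problem, and it is already difficult for closures of finitely generated ideals. Bourgain \cite{Bourgain} proved that $f$ lies in the closure of $\sum g_j\Hi$ if $|f|\le\alpha(\sum|g_j|)$ on $\bD$, where $\alpha(t)/t\to0$ as $t\to0$. He also showed that $|f|\le\sum|g_j|$ is not enough. The structure theorems in the literature restrict the \emph{hull} of the ideal, that is, its zero set in the maximal ideal space. Gorkin, Hedenmalm and Mortini \cite{GHM} treated hulls in the Shilov boundary, and Gorkin and Mortini \cite{GM} treated hulls made of one-point Gleason parts. Gorkin, Izuchi and Mortini \cite{GIM} treated hulls contained in the union of the nontrivial Gleason parts. The result closest to ours concerns this last class \cite{II}.

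\begin{theorem}[K.~J. Izuchi, Y. Izuchi]\label{T:izuchi}
A countably generated closed ideal of $\Hi$ whose hull lies in the union of the nontrivial Gleason parts is generated by two Carleson--Newman Blaschke products.
\end{theorem}

Here we solve the description problem for all countably generated closed ideals, and more generally for all countably generated closed submodules. Gleason parts play no role in the proofs.

Section \ref{S:prelim} fixes notation and records two forms of Wolff's $\dbar$ estimate.

Section \ref{S:rank} contains the main analytic argument. We show that an analytic $2\times2$ matrix with small determinant is uniformly close to an analytic matrix of rank one (Proposition \ref{P:rank}).

In Section \ref{S:modules} we deduce our main result, which says that greatest common divisors exist up to an arbitrarily small error (Theorem \ref{T:gcd}). Below, $|\cdot|$ is the Euclidean norm.

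\begin{theorem}\label{T:intro1}
Let $g=(g_1,\dots,g_n)\in(\Li)^n$ and $\eps>0$. There are $d\in g_1\Hi+\dots+g_n\Hi$ and $k\in(\Hi)^n$ such that
\[
|k|=1\quad\text{and}\quad|g-dk|\le\eps|g|\qquad\text{almost everywhere on }\bT .
\]
The coefficients of $d$ can be bounded in terms of $n$ and $\eps$ alone.
\end{theorem}

One cannot take $\eps=0$, even for $g\in(\Hi)^2$. Theorems \ref{T:corona} and \ref{T:CM} each follow from Theorem \ref{T:intro1} in a few lines. An iteration makes the divisibility exact, and gives the following counterpart of Theorem \ref{T:beurling} for the norm topology (Theorem \ref{T:chain}).

\begin{theorem}\label{T:intro2}
The countably generated closed submodules of $\Li$ are exactly the spaces
\[
\ol{\bigcup_{n\ge1}d_n\Hi},\qquad\text{where } d_n\in\Li\text{ and }d_n\in d_{n+1}\Hi .
\]
If the submodule contains an invertible element of $\Li$, then one can take $d_n=q\,\ol{u_1\cdots u_{n-1}}$ with $q$ unimodular and every $u_j$ inner.
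\end{theorem}

Section \ref{S:ideals} deals with ideals. For a Blaschke sequence $Z$, counted with multiplicity and possibly finite or empty, and a finite positive measure $\mu$ on $\bT$, put
\[
F_{Z,\mu}(z)=B_Z(z)\exp\Big(-\int_\bT\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta)\Big),
\]
where $B_Z$ is the Blaschke product with zeros $Z$. Beurling's theorem describes a weak-$*$ closed ideal by one pair $(Z,\mu)$. For the norm topology we need a decreasing sequence of pairs (Theorem \ref{T:ideals}).

\begin{theorem}\label{T:intro3}
The nonzero countably generated closed ideals of $\Hi$ are exactly the spaces
\[
\ol{\bigcup_{n\ge1}F_{Z_n,\mu_n}\Hi},\qquad\text{where }Z_1\supset Z_2\supset\cdots\text{ and }\mu_1\ge\mu_2\ge\cdots\ge0.
\]
Every nonzero closed ideal is the union of an upward directed family of these.
\end{theorem}

The sequence $(Z_n,\mu_n)$ is not unique, and we do not claim a normal form for ideals that are not countably generated.

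Our last result shows that the number of generators in Theorem \ref{T:izuchi} does not depend on the hull, or even on analyticity (Theorem \ref{T:two} and Corollary \ref{C:douglas}).

\begin{theorem}\label{T:intro4}
Every countably generated closed submodule of $\Li$ is generated by two functions. So is every countably generated closed ideal of a closed algebra between $\Hi$ and $\Li$.
\end{theorem}

\section{Background and notation}\label{S:prelim}

Our reference for Hardy spaces is \cite{Garnett}. We write $|\cdot|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix, and $\|\cdot\|$ for its essential supremum on $\bT$. If $p$ is a column and $k$ is a row, then $|pk|=|p|\,|k|$. The letter $C$ denotes absolute constants, $C_\tau$ denotes constants depending only on $\tau$, and $dA$ is area measure.

For $w\in\bD$ put
\[
b_w(z)=\frac{z-w}{1-\bar wz},\qquad \rho(z,w)=|b_w(z)|,
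\]
and
\[
\phi_w(z)=1-|b_w(z)|^2=(1-|z|^2)|b_w'(z)|.
\]
Direct computation gives
\begin{equation}\label{E:phi}
|\nabla\phi_w|\le2|b_w'|,\qquad\int_\bD|\Delta\phi_w|\,dA=\int_\bT|\partial_n\phi_w|\,ds=4\pi,
\end{equation}
and
\begin{equation}\label{E:harnack}
\phi_w(z)\le C\phi_w(z')\qquad\text{if }\rho(z,z')\le1/2 .
\end{equation}
For a measurable function $u\ge0$ on $\bD$, define
\[
N_0(u)=\sup_{w\in\bD}\int_\bD u\,|b_w'|\,dA,\qquad N_1(u)=\sup_{w\in\bD}\int_\bD u\,\phi_w\,dA .
\]
These are the Carleson norms of the measures $u\,dA$ and $(1-|z|^2)u\,dA$. Carleson's embedding theorem states that
\begin{align*}
\int_\bD|h|^pu\,dA&\le CN_0(u)\|h\|_p^p,\\
\int_\bD|h|^p(1-|z|^2)u\,dA&\le CN_1(u)\|h\|_p^p
\end{align*}
for $h\in H^p$ and $p=1,2$.

The first lemma combines the two classical $\dbar$ estimates, due to Carleson and H\"ormander and to Wolff (see \cite[Chapter VIII]{Garnett}).

\begin{lemma}\label{L:wolff}
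Let $\Phi,\Psi_0,\Psi_1$ be smooth on $\ol\bD$, with $\dbar\Phi=\Psi_0+\Psi_1$. Then
\[
\dist(\Phi|_\bT,\Hi)\le C\Big(N_0(|\Psi_0|)+N_1(|\Psi_1|^2)^{1/2}+N_1(|\partial\Psi_1|)\Big).
\]
\end{lemma}

\begin{proof}
By duality and Stokes' theorem, the distance is the supremum of $\frac1\pi|\int_\bD h\,\dbar\Phi\,dA|$ over polynomials $h$ with $\|h\|_1\le1$. The embedding theorem bounds the contribution of $\Psi_0$. Since $\partial(1-|z|^2)=-\bar z$, integration by parts gives
\begin{align*}
\Big|\int_\bD h\Psi_1\,dA\Big|&=\Big|\int_\bD(1-|z|^2)\big(h\Psi_1+\partial(zh\Psi_1)\big)\,dA\Big|\\
&\le\int_\bD(1-|z|^2)\big(|h|\,|\partial\Psi_1|+(2|h|+|h'|)|\Psi_1|\big)\,dA .
\end{align*}
The first term is at most $CN_1(|\partial\Psi_1|)$. For the second, write $h=h_1h_2$ with $\|h_1\|_2,\|h_2\|_2\le1$. Then $\int_\bD(1-|z|^2)(|h_j|^2+|h_j'|^2)\,dA\le C$. The Cauchy--Schwarz inequality and the embedding theorem give the bound $CN_1(|\Psi_1|^2)^{1/2}$.
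\end{proof}

The second lemma is Wolff's proof of the corona theorem, applied to data that need not be bounded below.

\begin{lemma}\label{L:corona}
Let $\tau>0$, and let $f=(f_1,\dots,f_4)$ be holomorphic near $\ol\bD$ with $|f|\le1$ on $\ol\bD$. On the set $O=\{z\in\bD:|f(z)|>\tau\}$ there are holomorphic functions $x_j$ with $\sum f_jx_j=1$ and $|x_j|\le C_\tau$.
\end{lemma}

\begin{proof}
Fix smooth functions $\alpha_j$ on $\bC^4$ with $\alpha_j(w)=\bar w_j/|w|^2$ for $|w|\ge\tau$. Put $y_j=\alpha_j\circ f$ and $\Psi_{jk}=y_j\dbar y_k$. By the chain rule,
\[
|\Psi_{jk}|\le C_\tau|f'|,\qquad|\partial\Psi_{jk}|\le C_\tau|f'|^2 .
\]
Green's formula, \eqref{E:phi} and the identity $\Delta|f|^2=4|f'|^2$ show that $N_1(|f'|^2)\le C$. Take a smooth solution of $\dbar v=\Psi_{jk}$ near $\ol\bD$ and subtract a function in $\Hi$ provided by Lemma \ref{L:wolff}. We obtain a bounded solution $v_{jk}$ on $\bD$ whose radial limits are at most $C_\tau$ in modulus almost everywhere.

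We have $|\Delta v_{jk}|=4|\partial\Psi_{jk}|\le C_\tau\Delta|f|^2$. So $\operatorname{Re}(cv_{jk})+C_\tau|f|^2$ is bounded and subharmonic for every constant $c$ of modulus one. Hence $|v_{jk}|\le C_\tau$ throughout $\bD$. Put
\[
x_j=y_j+\sum_k(v_{jk}-v_{kj})f_k .
\]
On $O$ we have $\sum f_ky_k=1$ and $\sum f_k\dbar y_k=0$. Therefore $\sum f_jx_j=1$ and $\dbar x_j=0$ there.
\end{proof}

We use four more published results.
\begin{enumerate}
\item[(A)] Every holomorphic line bundle on a noncompact Riemann surface is trivial \cite[\S30]{Forster}.
\item[(B)] (Gr\"otzsch.) Let $U\subset\bD$ be a closed Jordan domain of $\rho$-diameter $r$. If $\bD\setminus U$ is conformally equivalent to $\{1<|z|<R\}$, then $R\le4/r$ \cite[Chapter II, \S\S1--2]{LV}.
\item[(C)] (Matrix Fej\'er--Riesz theorem.) A matrix trigonometric polynomial that is positive definite at every point of $\bT$ equals $W^*W$ on $\bT$, for a matrix polynomial $W$ that is invertible at every point of $\ol\bD$ \cite{Rosenblum}.
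\item[(D)] (Su\'arez.) The pairs $(k_1,k_2)$ with $k_1\Hi+k_2\Hi=\Hi$ are dense in $\Hi\times\Hi$ \cite{Suarez}.
\end{enumerate}
The last one is needed only for Theorem \ref{T:intro4}.

\section{Rank one approximation in $\Hi$}\label{S:rank}

Suppose that an analytic matrix $W$ is nearly of rank one. As in Carleson's work \cite{Carleson}, we remove from the disc a region where $W$ is small. On the rest, $W$ is close to the product of a holomorphic column and a holomorphic row. If both factors were small along the holes, we could cut them off and correct them to functions in $\Hi$. Periods prevent us from balancing the two factors exactly. The first lemma shows that the loss at each hole depends only on the size of that hole. The second handles the holes that are so small that the loss matters.

In both lemmas, $U_1,\dots,U_m\subset\bD$ are disjoint closed Jordan domains with real-analytic boundaries, $\rho_j$ is the $\rho$-diameter of $U_j$, and
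\[
\Omega=\bD\setminus\bigcup_jU_j .
\]
We allow $m=0$. No constant depends on $m$.

\begin{lemma}\label{L:periods}
Let $v$ be a real-valued real-analytic function on $\partial\Omega$. There is a zero-free holomorphic function $F$ near $\ol\Omega$ such that $\log|F|=v$ on $\bT$ and
\[
\big|\log|F|-v\big|\le\frac12\log\frac4{\rho_j}\qquad\text{on }\partial U_j,\quad1\le j\le m.
\]
\end{lemma}

\begin{proof}
Extend $v$ harmonically to $\Omega$. Let $\U$ be the $m$-dimensional space of real harmonic functions $u$ on $\Omega$ that vanish on $\bT$ and take a constant value $u_j$ on each $\partial U_j$. All these functions continue harmonically across $\partial\Omega$. With $\partial_n$ the outer normal derivative for $\Omega$, put
\[
a_j(u)=\frac1{2\pi}\int_{\partial U_j}\partial_nu\,ds .
\]
By Green's formula, the Dirichlet inner product on $\U$ satisfies
\[
\langle u,u'\rangle:=\frac1{2\pi}\int_\Omega\nabla u\cdot\nabla u'\,dA=\sum_ju_j\,a_j(u').
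\]
Hence $a=(a_1,\dots,a_m):\U\to\bR^m$ is injective, and so bijective. Define $e_j\in\U$ by $a_i(e_j)=\delta_{ij}$. Then $\langle u,e_j\rangle=u_j$ for all $u\in\U$.

The set of $u\in\U$ with $a(v+u)\in\bZ^m$ is a translate of the lattice generated by the $e_j$. Choose $u$ of least norm in this set. Comparing $u$ with $u\pm e_j$ gives
\[
|u_j|=|\langle u,e_j\rangle|\le\tfrac12\lambda_j,\qquad\text{where }\lambda_j=\langle e_j,e_j\rangle .
\]
The harmonic conjugate of $v+u$ has periods in $2\pi\bZ$. So $v+u=\log|F|$ for a zero-free holomorphic function $F$ near $\ol\Omega$.

It remains to estimate $\lambda_j$. Extend $e_j/\lambda_j$ by constants to the holes. The resulting Lipschitz function equals $1$ on $U_j$ and $0$ on $\bT$, and its Dirichlet integral is $2\pi/\lambda_j$. If $\bD\setminus U_j$ is conformally equivalent to $\{1<|z|<R\}$, the least Dirichlet integral with these boundary values is $2\pi/\log R$. Thus $\lambda_j\le\log R\le\log(4/\rho_j)$ by (B).
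\end{proof}

\begin{lemma}\label{L:fill}
Let $0<r,s\le1/4$, let $K\ge1$, and let $J\subset\{1,\dots,m\}$. Suppose that there are points $w_j\in\bD$, $j\in J$, such that
\[
U_j\subset\{z:\rho(z,w_j)<r\}\quad\text{and}\quad\sup_{w\in\bD}\sum_{j\in J}\phi_w(w_j)\le K .
\]
Let $f$ be holomorphic near $\ol\Omega$, with $|f|\le1$ on $\ol\Omega$ and $|f|<s$ on $\partial U_j$ for every $j\notin J$. Then
\[
\dist(f|_\bT,\Hi)\le CK^2\Big(r+s\log\frac1s\Big).
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\gamma:\bC\to[0,1]$ that equals $0$ for $|\zeta|\le1$ and $1$ for $|\zeta|\ge2$. Put
\[
\gamma_j=\gamma(b_{w_j}/r),\qquad\chi=\prod_{j\in J}\gamma_j .
\]
Then $\chi=1$ near $\bT$, and $\chi=0$ near $U_j$ for $j\in J$. The derivatives of $\gamma_j$ are supported in $D_j=\{|b_{w_j}|\le2r\}$, and
\[
|\nabla\gamma_j|^2+|\Delta\gamma_j|\le Cr^{-2}|b_{w_j}'|^2,\qquad\int_{D_j}|b_{w_j}'|^2\,dA=4\pi r^2 .
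\]
On $D_j$ we have $\phi_{w_j}\ge3/4$. By \eqref{E:harnack}, both $\phi_w$ and $|b_w'|/|b_{w_j}'|=\phi_w/\phi_{w_j}$ are at most $C\phi_w(w_j)$ there. It follows that
\begin{align*}
\int_\bD|\nabla\gamma_j|\,|b_w'|\,dA&\le Cr\phi_w(w_j),\\
\int_\bD\big(|\nabla\gamma_j|^2+|\Delta\gamma_j|\big)\phi_w\,dA&\le C\phi_w(w_j).
\end{align*}
If $z\in D_j$ then $\phi_z(w_j)\ge3/4$, so no point lies in more than $2K$ of the discs $D_j$. The product rule now gives
\begin{equation}\label{E:chi}
N_0(|\nabla\chi|)\le CKr,\qquad N_1(|\nabla\chi|^2+|\Delta\chi|)\le CK^2 .
\end{equation}

Let $E=\{z\in\Omega:2s\le|f(z)|\le4s\}$, and put $Q=\chi|f'|^2$ on $E$ and $Q=0$ elsewhere. We claim that
\begin{equation}\label{E:Q}
N_1(Q)\le CK^2s^2\log(1/s).
\end{equation}
Fix a smooth convex function $\kappa$ on $\bR$ with bounded derivative, such that $\kappa=0$ on $(-\infty,0]$ and $\kappa''\ge16$ on $[\log2,\log4]$. Put $\ell=\kappa(\log|f/s|)$, with $\ell=0$ at the zeros of $f$. This function is smooth and subharmonic near $\ol\Omega$. We have $0\le\ell\le C\log(1/s)$ on $\ol\Omega$ and $\Delta\ell\ge s^{-2}|f'|^2$ on $E$. Near each $\partial U_j$, either $\chi$ or $\ell$ vanishes identically. So Green's formula gives
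\[
s^{-2}\int_\bD Q\phi_w\,dA\le\int_\Omega\chi\phi_w\Delta\ell\,dA
=\int_\Omega\ell\,\Delta(\chi\phi_w)\,dA-\int_\bT\ell\,\partial_n\phi_w\,ds .
\]
By \eqref{E:phi} and \eqref{E:chi}, the right side is at most $CK^2\log(1/s)$. This proves \eqref{E:Q}.

Now let $\beta(\zeta)=\zeta\gamma(\zeta/2s)$. Define $\Phi=\chi^2\beta(f)$ on $\ol\Omega$ and $\Phi=0$ on the holes. Near each $\partial U_j$, either $\chi$ or $\beta(f)$ vanishes, so $\Phi$ is smooth on $\ol\bD$. On $\bT$ we have $|\Phi-f|\le4s$. Moreover $\dbar\Phi=\Psi_0+\Psi_1$, where
\[
\Psi_0=2\chi\,\beta(f)\,\dbar\chi,\qquad\Psi_1=\chi^2\,(\dbar\beta)(f)\,\ol{f'}
\]
are also extended smoothly by zero. The function $\dbar\beta$ is supported in $2s\le|\zeta|\le4s$, and $|\dbar\beta|\le C$ and $|\partial\dbar\beta|\le C/s$. Therefore $|\Psi_0|\le C|\nabla\chi|$, $|\Psi_1|^2\le CQ$, and
\[
|\partial\Psi_1|\le C\big(\chi|\nabla\chi|\,|f'|+s^{-1}\chi^2|f'|^2\big)1_E\le Cs|\nabla\chi|^2+Cs^{-1}Q .
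\]
Lemma \ref{L:wolff}, together with \eqref{E:chi} and \eqref{E:Q}, completes the proof.
\end{proof}

We can now prove the approximation result in the form needed later. The extra hypotheses on $W$ will be removed in Corollary \ref{C:rank}.

\begin{proposition}\label{P:rank}
For every $\eps>0$ there is $\eta>0$ with the following property. Let $W$ be a $2\times2$ matrix polynomial such that
\[
1/4\le|W|<1\quad\text{and}\quad|\det W|<\eta\qquad\text{on }\bT .
\]
Then there are a column $p$ and a row $k$ with entries in $\Hi$ such that $\|p\|\le2$, $\|k\|\le2$ and $\|W-pk\|\le\eps$.
\end{proposition}

\begin{proof}
Let $0<\tau<2^{-9}$. We choose $\eta$ in terms of $\tau$ in Step 1, and $\tau$ in terms of $\eps$ in Step 5.

\emph{Step 1: exact rank one where $W$ is not small.}
Choose $R>1$ such that $|W|<1$ and $|\det W|<\eta$ for $|z|\le R$. Put
\[
O=\{z:|z|<R,\ |W(z)|>\tau/4\}.
\]
Lemma \ref{L:corona}, applied to the entries of $W(Rz)$, gives a holomorphic matrix $X$ on $O$ with $|X|\le C_\tau$ and $\operatorname{tr}(\operatorname{adj}(W)X)=1$. For scalars $a$ we then have
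\[
\det(W+aX)=\det W+a+a^2\det X .
\]
If $\eta$ is small enough in terms of $\tau$, the function
\[
a=\frac{-2\det W}{1+\sqrt{1-4\det W\det X}}
\]
is holomorphic on $O$ with $|a|\le2\eta$, and $V=W+aX$ satisfies
\[
\det V=0,\qquad|V-W|\le\tau/8 .
\]
So $V$ has rank exactly one at every point of $O$.

\emph{Step 2: the holes.}
By Sard's theorem, choose $t\in(\tau,2\tau)$ such that $t^2$ is a regular value of $|W|^2$. The set $\{z\in\ol\bD:|W(z)|\le t\}$ is a compact subset of $\bD$ with finitely many components. By the maximum principle, each component is a closed Jordan domain. Its boundary is real-analytic, and $|W|=t$ there. Let $U_1,\dots,U_m$ be the components that contain a point where $|W|\le t/4$, and choose such a point $w_j\in U_j$. Define $\Omega$ and $\rho_j$ as above. Then $|W|>t/4$ on $\ol\Omega$, so $\ol\Omega\subset O$.

The Schwarz lemma gives
\begin{equation}\label{E:schwarz}
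|W(z)-W(w_j)|\le2\rho(z,w_j),\qquad z\in\bD .
\end{equation}
Taking $z\in\partial U_j$, we get $\rho_j\ge3t/8$. Put
\[
J=\{j:\rho_j<t^{1/2}\},\qquad L=\log(8/t).
\]

\emph{Step 3: counting the small holes.}
We claim that
\begin{equation}\label{E:count}
\sum_{j\in J}\phi_w(w_j)\le CL^2\qquad\text{for all }w\in\bD .
\end{equation}
The function $u=\log\max(|W|,t/2)$ is continuous and subharmonic, and $-L\le u\le0$ on $\ol\bD$. Let $\nu=\Delta u/2\pi$ be its Riesz measure. Since $1-x^2\le2\log(1/x)$ for $0<x\le1$, the Riesz decomposition on $\bD$ gives
\[
\int_\bD\phi_w\,d\nu\le2\int_\bD\log\frac1{\rho(z,w)}\,d\nu(z)\le2L .
\]
Next, $u=\log t$ on $\partial U_j$. By \eqref{E:schwarz}, $u=\log(t/2)$ on the disc $\{\rho(z,w_j)<t/8\}$, so this disc has $\nu$-measure zero. The Green function of the interior of $U_j$ is at most that of $\bD$. Hence the Riesz decomposition on $U_j$, evaluated at $w_j$, gives
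\[
\log2\le\int_{U_j}\log\frac1{\rho(z,w_j)}\,d\nu(z)\le L\,\nu(U_j).
\]
For $j\in J$, this and \eqref{E:harnack} give $\phi_w(w_j)\le CL\int_{U_j}\phi_w\,d\nu$. Summing over $j\in J$ proves \eqref{E:count}.

\emph{Step 4: a balanced factorization.}
The ranges of the matrices $V(z)$ form a holomorphic line bundle near $\ol\Omega$. By (A), we can write $V=p_0k_0$ there, with a nowhere vanishing holomorphic column $p_0$ and a nowhere vanishing holomorphic row $k_0$. Apply Lemma \ref{L:periods} to $v=\frac12\log(|k_0|/|p_0|)$, and put $p_1=Fp_0$ and $k_1=k_0/F$. Then $V=p_1k_1$, and
\[
|p_1|^2=|k_1|^2=|V|\le2\qquad\text{on }\bT .
\]
On $\partial U_j$ we have $|V|\le2t$, and therefore
\[
\max(|p_1|^2,|k_1|^2)\le|V|\,\frac4{\rho_j}\le\frac{8t}{\rho_j}.
\]
Since $\rho_j\ge3t/8$, the right side is less than $25$. By the maximum principle, $|p_1|,|k_1|\le5$ on $\ol\Omega$. For $j\notin J$ the same inequality gives $|p_1|,|k_1|<5t^{1/4}$ on $\partial U_j$.

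\emph{Step 5: filling the holes.}
Apply Lemma \ref{L:fill} to each entry of $p_1/5$ and $k_1/5$, with $r=t^{1/2}$, $s=t^{1/4}$ and $K=CL^2$. We obtain a column $p$ and a row $k$ over $\Hi$ with
\[
\|p-p_1\|+\|k-k_1\|\le\delta,\qquad\text{where }\delta=C\tau^{1/4}\log^5(8/\tau).
\]
If $\tau$ is small enough, then $\delta\le2-\sqrt2$, so $\|p\|,\|k\|\le2$. Also
\[
\|W-pk\|\le\|W-V\|+\|p_1k_1-pk\|\le\tau/8+2\delta ,
\]
which is at most $\eps$ for small $\tau$.
\end{proof}

\section{Description of the submodules of $\Li$}\label{S:modules}

To pass from analytic matrices to arbitrary bounded functions, we apply Proposition \ref{P:rank} to a spectral factor of $g^*g+\sigma^2I$. Here $g$ and $k$ are rows and $h$ is a column, so $gh$ is a scalar function.

\begin{theorem}\label{T:gcd}
For $n\ge1$ and $0<\eps<1$ there is a constant $C(n,\eps)$ with the following property. For every $g\in(\Li)^n$ there are $h,k\in(\Hi)^n$ such that $\|h\|\le C(n,\eps)$ and
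\[
|k|=1,\qquad|g-(gh)k|\le\eps|g|\qquad\text{almost everywhere on }\bT .
\]
\end{theorem}

\begin{proof}
The case $n=1$ is trivial. In the other cases it is enough to obtain the bound $3\eps|g|$ for every $\eps<1/3$.

Let $n=2$. Choose a measurable row $g_0$ with $|g_0|=1/3$ and $g=3|g|g_0$. Spheres in $\bC^2$ are path connected, so $g_0$ is an almost everywhere limit of continuous rows of length $1/3$. By Fej\'er's theorem there are rows $g_m$, $m\ge1$, of trigonometric polynomials such that $1/4\le|g_m|\le1/2$ and $g_m\to g_0$ almost everywhere.

Take $\eta$ from Proposition \ref{P:rank}, and put $\sigma=\min(\eta,1/2)$. Fix $m$. By (C), there is a matrix polynomial $W$, invertible on $\ol\bD$, with
\[
W^*W=g_m^*g_m+\sigma^2I\qquad\text{on }\bT .
\]
On $\bT$, this identity shows that $|g_mW^{-1}|\le1$, that the operator norm of $W^{-1}$ is at most $1/\sigma$, and that
\[
|W|^2=|g_m|^2+2\sigma^2\in\big[\tfrac1{16},\tfrac34\big],\qquad|\det W|=\sigma\big(|g_m|^2+\sigma^2\big)^{1/2}<\eta .
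\]
Let $p_m$ and $k_m$ be given by Proposition \ref{P:rank}, and put $h_m=W^{-1}p_m\in(\Hi)^2$. Then $\|h_m\|\le2/\sigma$, $\|k_m\|\le2$, and
\[
|g_m(I-h_mk_m)|=|g_mW^{-1}(W-p_mk_m)|\le\eps\qquad\text{almost everywhere.}
\]

After passing to a subsequence, $h_m\to h$ and $k_m\to k$ locally uniformly in $\bD$. The bounded sequence $h_mk_m$ then converges to $hk$ pointwise in $\bD$, and hence weak-$*$. Since $g_m\to g_0$ boundedly almost everywhere, $g_m(I-h_mk_m)$ converges weak-$*$ to $g_0(I-hk)$. Thus $|g_0-g_0hk|\le\eps$, and so
\[
|g-(gh)k|\le3\eps|g| .
\]
We also have $|h|\,|k|\ge3|g_0hk|\ge1-3\eps$, so $|k|$ is bounded below on $\bT$. Divide $k$ by the outer function with modulus $|k|$, and multiply $h$ by it. This leaves $hk$ unchanged and gives $|k|=1$ and $\|h\|\le4/\sigma$.

For $n>2$ we use induction. Write $g=(g',f)$ with $g'\in(\Li)^{n-1}$. Choose $d'=g'h'$ and $k'$ with $|k'|=1$ and $|g'-d'k'|\le\eps|g'|$. Then $|(d',f)|\le2|g|$. The case $n=2$ gives $d\in d'\Hi+f\Hi$ and a row $(a,b)\in(\Hi)^2$ of length one such that
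\[
|(d',f)-d(a,b)|\le2\eps|g| .
\]
The row $k=(ak',b)$ has length one, and $|g-dk|\le3\eps|g|$. Finally, $d=gh$ with $\|h\|$ bounded in terms of $n$ and $\eps$.
\end{proof}

Here is how the two classical theorems follow. In the situation of Theorem \ref{T:corona}, put $d=gh$. The maximum principle gives $|d|\ge|g|-\eps\|g\|$ on $\bD$, so $d$ is invertible in $\Hi$ when $\eps$ is small. This is not an independent proof, since we used Wolff's method in Lemma \ref{L:corona}.

For Theorem \ref{T:CM}, let $f$ belong to a closed algebra $\B$ with $\Hi\subset\B\subset\Li$. Theorem \ref{T:gcd} for $g=(1,f)$ gives $d\in\B$ and $k_1,k_2\in\Hi$ with $dk_1$ as close as we like to $1$ and $dk_2$ as close as we like to $f$. Then $k_1$ is invertible in $\B$. So its outer factor is invertible in $\Hi$, and its inner factor $\theta$ satisfies $\bar\theta\in\B$. The function
\[
(dk_2)(dk_1)^{-1}=k_2/k_1\in\bar\theta\Hi
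\]
is close to $f$, as required. This argument does not give Marshall's refinement that interpolating Blaschke products suffice.

We also obtain the general form of Proposition \ref{P:rank}.

\begin{corollary}\label{C:rank}
For $n\ge1$ and $0<\eps<1$ there is $\eta>0$ with the following property. Let $W$ be a matrix over $\Hi$ with $n$ columns and $\|W\|\le1$. Suppose that $\|W-Y\|\le\eta$ for a measurable matrix $Y$ of rank at most one almost everywhere. Then $\|W-pk\|\le\eps$ for a column $p$ and a row $k$ over $\Hi$.
\end{corollary}

\begin{proof}
Assume $\eta\le1$. Write $Y=ug$, where $u$ is a measurable unit column and $g$ is a row with $|g|\le2$. Apply Theorem \ref{T:gcd} to $g$ and $\eps/4$, and put $p=Wh$. Then
\[
\|W-pk\|\le\|g-ghk\|+\eta(1+\|h\|)\le\eps/2+\eta\big(1+C(n,\eps/4)\big).\qedhere
\]
\end{proof}

We turn to the structure of closed submodules. The bound $\|k\|\le1$ in Theorem \ref{T:gcd} keeps errors from growing under iteration.

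\begin{theorem}\label{T:chain}
Let $\M\subset\Li$ be a countably generated closed submodule. There are $d_n\in\M$ and $u_n\in\Hi$ with $\|u_n\|\le1$ such that
\[
d_n=u_nd_{n+1}\quad\text{and}\quad\M=\ol{\bigcup_{n\ge1}d_n\Hi}.
\]
If $\M$ contains an invertible element of $\Li$, then the $d_n$ can be chosen unimodular and the $u_n$ inner.
\end{theorem}

\begin{proof}
Let $(f_n)$ be a generating sequence in which each term occurs infinitely often. Put $e_1=f_1$. Given $e_n\in\M$, apply Theorem \ref{T:gcd} to $(e_n,f_n)$. This gives $e_{n+1}\in\M$ and $u_n,v_n$ in the unit ball of $\Hi$ with
\[
\|e_n-u_ne_{n+1}\|\le2^{-n},\qquad\|f_n-v_ne_{n+1}\|\le2^{-n}.
\]
For fixed $n$, the terms with indices $m$ and $m+1$ of the sequence $(u_n\cdots u_{m-1}e_m)_{m\ge n}$ differ by at most $2^{-m}$. So the norm limit
\[
d_n=\lim_{m\to\infty}u_n\cdots u_{m-1}e_m
\]
exists and belongs to $\M$. We have $d_n=u_nd_{n+1}$ and $\|d_n-e_n\|\le2^{1-n}$. Hence $\|f_n-v_nd_{n+1}\|\le2^{1-n}$. Each generator occurs infinitely often, so it lies in the closure of the increasing union $\bigcup d_n\Hi$. That closure is therefore $\M$.

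Suppose that $\M$ contains an invertible element. The invertible elements form an open set, so some multiple of some $d_N$ is invertible. Then $d_n$ is invertible in $\Li$ for all $n\ge N$. Discard the earlier terms, and divide each $d_n$ by the outer function with modulus $|d_n|$. This does not change $d_n\Hi$. The new $d_n$ are unimodular, and the quotients $d_n/d_{n+1}\in\Hi$ are inner.
\end{proof}

Conversely, the closure of the union of an increasing sequence of cyclic modules is a countably generated closed submodule. This proves Theorem \ref{T:intro2}.

\section{Ideals and their generators}\label{S:ideals}

By the canonical factorization, every nonzero function in the unit ball of $\Hi$ can be written uniquely as $cF_{Z,\mu}$ with $|c|=1$. Under multiplication, both the zero sequences and the measures add. The function $F_{Z,\mu}$ is inner exactly when $\mu$ is singular.

\begin{theorem}\label{T:ideals}
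Let $\I$ be a nonzero countably generated closed ideal of $\Hi$. There are Blaschke sequences $Z_1\supset Z_2\supset\cdots$ and finite measures $\mu_1\ge\mu_2\ge\cdots\ge0$ such that
\[
\I=\ol{\bigcup_{n\ge1}F_{Z_n,\mu_n}\Hi}.
\]
They can be chosen so that the following hold.
\begin{enumerate}
\item[\rm(i)] The limit $\mu$ of the $\mu_n$ is singular, and the weak-$*$ closure of $\I$ is $F_{Z,\mu}\Hi$, where $Z=\bigcap Z_n$.
\item[\rm(ii)] If the hull of $\I$ misses the Shilov boundary, then every $\mu_n$ is singular.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $d_n\in\I$ from Theorem \ref{T:chain}. After discarding finitely many terms, all $d_n$ are nonzero. Let $o_n$ be the outer function with modulus $\max(|d_n|,1/n)$. It is invertible in $\Hi$, so $G_n=d_n/o_n$ satisfies $G_n\Hi=d_n\Hi$. On $\bT$ the moduli
\[
|G_n|=\min(1,n|d_n|)
\]
increase to $1$ almost everywhere. Hence $G_n$ and $G_n/G_{n+1}$ lie in the unit ball of $\Hi$. Write $G_n=c_nF_{Z_n,\mu_n}$. Uniqueness of the factorization gives $Z_n\supset Z_{n+1}$ and $\mu_n\ge\mu_{n+1}$.

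The absolutely continuous part of $\mu_n$ has density $-\log|G_n|$, which decreases to $0$. So $\mu$ is singular. The inner function $F_{Z,\mu}$ divides every $F_{Z_n,\mu_n}$, and it is their bounded pointwise limit. This proves (i).

If the hull misses the Shilov boundary, then by compactness there are $g_1,\dots,g_N\in\I$ with $\sum|g_j|$ bounded below on $\bT$. By Theorem \ref{T:gcd}, $\I$ contains an invertible element of $\Li$. So we may choose all $d_n$ unimodular, and then every $G_n$ is inner. This proves (ii).
\end{proof}

Conversely, decreasing data $(Z_n,\mu_n)$ give an increasing sequence of principal ideals. Moreover, every closed ideal is the upward directed union of its countably generated closed subideals. This proves Theorem \ref{T:intro3}.

Next we combine the structure theorem with Su\'arez's theorem (D).

\begin{theorem}\label{T:two}
Let $\M\subset\Li$ be a countably generated closed submodule. The pairs $(f,g)$ such that $\M=\ol{f\Hi+g\Hi}$ form a dense $G_\delta$ subset of $\M\times\M$.
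\end{theorem}

\begin{proof}
Take $d_n$ from Theorem \ref{T:chain}. The set in question is the intersection of the open sets
\[
O_{n,m}=\{(f,g)\in\M\times\M:\dist(d_n,f\Hi+g\Hi)<1/m\}.
\]
By Baire's theorem it suffices to show that each $O_{n,m}$ is dense. Any pair in $\M\times\M$ can be approximated by a pair $(d_Nk_1,d_Nk_2)$ with $N\ge n$ and $k_1,k_2\in\Hi$. By (D), we may assume that $k_1\Hi+k_2\Hi=\Hi$. Then
\[
d_n\in d_N\Hi=d_Nk_1\Hi+d_Nk_2\Hi ,
\]
so the approximating pair lies in $O_{n,m}$.
\end{proof}

\begin{corollary}\label{C:douglas}
Let $\B$ be a closed algebra with $\Hi\subset\B\subset\Li$, and let $\I$ be a countably generated closed ideal of $\B$. There are $f,g,d_n\in\I$ with $d_n\in d_{n+1}\Hi$ such that
\[
\I=\ol{\bigcup_{n\ge1}d_n\B}=\ol{f\B+g\B}.
\]
\end{corollary}

\begin{proof}
Let $\M\subset\I$ be the closed $\Hi$-submodule generated by a countable set of generators of $\I$. Any set that generates $\M$ also generates $\I$ as a closed ideal of $\B$. Apply Theorems \ref{T:chain} and \ref{T:two} to $\M$.
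\end{proof}

The number two is best possible. Let $(z_j)$ be an infinite Blaschke sequence, let $B_n$ be the Blaschke product with zeros $(z_j)_{j\ge n}$, and put $\I=\ol{\bigcup B_n\Hi}$. Every function in $\I$ tends to zero along $(z_j)$, so $\I$ is proper. Suppose that $\I=\ol{f\Hi}$. Since $B_1\in\I$, the function $f$ is bounded below on $\bT$, and so $\I=\theta\Hi$ with $\theta$ inner. But $\theta$ divides every $B_n$, so it is constant, a contradiction. Applied to a generating pair of $\I$, this also shows that Theorem \ref{T:intro1} fails for $\eps=0$.

We end with a problem that our method leaves open. Lemma \ref{L:periods} uses the fact that the periods of a line bundle form an abelian group, and we have no substitute for bundles of higher rank.

\begin{question}
Is every countably generated closed $\Hi$-submodule of $(\Li)^r$ the closure of an increasing union of submodules with $r$ generators?
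\end{question}

\end{document}
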